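# Worlds, brackets and the finite model property of $m$-transitive modal logics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the modal logic of $m$-transitive frames has the finite model property and is decidable, for every $m$. For $m\ge 2$ this was an open problem, part of Problem 11.2 of Chagrov and Zakharyaschev. We prove the stronger fact that these frames admit filtration. The proof is written in a bracket notation adapted from Dowek and Jiang: worlds lose their names and are known only through the nested expressions they realize. The result holds with several modalities and extends to tense logic and to propositional dynamic logic with converse. The same construction gives filtrations for other classes of frames in which long paths can be shortened.

## Introduction

In the modal logic K, a satisfiable formula has a finite model for a simple reason. We colour each point of a model with the set of the subformulas it satisfies, and we identify the points that have the same colour. This operation, called filtration, preserves truth and leaves finitely many points, so K is decidable. On transitive frames the quotient may lose transitivity, but the missing edges can be added without harm.

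Things change when the frame is only *$m$-transitive*, that is, when every point reachable from $x$ is reachable from $x$ in at most $m$ steps. For instance, take $m=2$ and the frame
$$x_0\to x_1\to x_2\qquad\qquad y_2\to y_3$$
coloured by the indices, with a formula saying that the successors of a point of colour $i$ have colour $i+1$. Identifying $x_2$ and $y_2$ creates a path of length three, and no edge may be added to shorten it. In general, such a path asks for an intermediate point, whose colour is not determined by those of its ends. A tableau invents a fresh name for this point. The new point lies on new long paths, and these ask for further names.

We may try to separate $x_2$ from $y_2$ by recording, in the colour of each point, the colours it sees. But the difficulty comes back for the new colours, and the refinement need not stop. On the frame $(\mathbb N,>)$ with one colour, each round separates one more point from the others, although a single reflexive point would be a good quotient.

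There is a second difficulty. A point is reachable from itself in zero steps, while a copy of this point is not. So a point cannot always be replaced by another one that looks the same. This already matters for $m=1$, where the logic is wK4, whose finite model property [1] was proved about forty years after that of K4.

For $m\geq 2$, the finite model property of the logic of $m$-transitive frames is part of Problem 11.2 in [3]. It is recorded as open in [5, 16], and its decidability is asked in [15, Question 2]. The known results assume more about the frames. Jansana [12] treats the case where reachability is an equivalence relation, and Kudinov and Shapirovsky [15] treat frames of finite height. Filtrations are known for the conditions $R^n\subseteq R$ [11] and $R^n\subseteq R\cup R^0$ [16]. Dvorkin [5] proves the finite model property for further analogues of K4, wK4 and GL.

Fresh names also accumulate in proof search for positive minimal predicate logic. There, Dowek and Jiang [4] avoid naming eigenvariables: they enclose parts of the context in brackets, clean the resulting expressions, and show that only finitely many can occur. We borrow their notation and terminology. A world is described by the bracketed expressions it realizes, and accessibility is replaced by a relation that depends on these descriptions alone.

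The finiteness argument of [4] is a bound on the nesting of brackets. We have no such bound, and we use Kruskal's theorem [14] in its place. Piazza [17] and Fernández-Duque [7] have used this theorem for the intuitionistic modal logic IK4, the latter together with Fine's selection of maximal points [8]. Our bracketed expressions are close to the simulation formulas of [6], and our Proposition 3.1 is a form of the decomposition of a downward closed set into finitely many ideals (see [9]).

Two further steps are needed here. The first is a finite family of sets of expressions, closed under intersection, that lets us map *every* point to a representative compatibly with all its predecessors. This is what produces a filtration. The second is to let a bracket stand for a whole cluster, which deals with paths of length zero.

We obtain that $m$-transitive frames admit filtration (Proposition 4.3). As in [13], such a result carries over to richer languages. We deduce the finite model property and decidability for the basic language, for tense logic, and for propositional dynamic logic with converse (Proposition 5.3). In the last section, we build filtrations for other conditions on the lengths of paths.

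## 1 Frames and filtrations

A *frame* is a structure $F=(W,R_1,\dots,R_k)$ where $W$ is a non-empty set and the $R_i$ are binary relations on $W$. We write $R$ for $R_1\cup\dots\cup R_k$, $R^n$ for its $n$-th power, $R^0$ for the identity and $R^*$ for the union of all the $R^n$. A *path* is a path for $R$.

**Definition 1.1 ($m$-transitive frames)** A frame is *$m$-transitive* if $R^{m+1}\subseteq R^0\cup\dots\cup R^m$ or, equivalently, if $R^*=R^0\cup\dots\cup R^m$.

Write $\Diamond A$ for $\Diamond_1A\vee\dots\vee\Diamond_kA$. By Sahlqvist's theorem (see [3]), the logic of these frames is axiomatized over the least normal logic by
$$\Diamond^{m+1}p\to p\vee\Diamond p\vee\dots\vee\Diamond^m p .$$

A *colouring* of a frame is a function $c$ from $W$ to a finite set. A pair of colours $(a,b)$ is *$i$-allowed* if there are points $x$ and $y$ such that $x\,R_i\,y$, $c(x)=a$ and $c(y)=b$.

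**Definition 1.2 (Filtration)** A *filtration* of a coloured frame $(F,c)$ is given by a finite frame $F'=(U,R'_1,\dots,R'_k)$, a colouring $c'$ of $F'$ and a surjection $h:W\to U$ such that

- $c'(h(x))=c(x)$,
- if $x\,R_i\,y$ then $h(x)\,R'_i\,h(y)$,
- if $u\,R'_i\,v$ then the pair $(c'(u),c'(v))$ is $i$-allowed in $(F,c)$.

When the colour of a point is the set of the subformulas it satisfies, this is a filtration in the usual sense.

We view a coloured frame as a first-order structure, with a unary predicate for each colour. *Definable* always means definable by a first-order formula without parameters. A function with a finite image is definable if its fibres are, and a filtration is definable if $h$ is. A class of frames *admits definable filtration* if every colouring of every frame of the class has a definable filtration whose frame $F'$ is in the class.

A *scheme* $\sigma$ consists of a finite coloured frame $(F',c')$ and of a first-order formula $\theta_u(x)$ for each point $u$ of $F'$. As $F'$ is finite, a single first-order sentence $\mathrm{Fil}(\sigma)$ expresses that the $\theta_u$ define the fibres of a filtration onto $(F',c')$.

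Every structure has an $\omega$-saturated elementary extension [2]. In such a structure, which we call *saturated*, a set of formulas in one free variable and finitely many parameters is satisfied by some point as soon as each of its finite subsets is.

**Proposition 1.1** *Consider a class of frames defined by a first-order sentence. If every saturated coloured frame of the class has a definable filtration in the class, then the class admits definable filtration.*

*Proof.* Let $(F,c)$ be a coloured frame of the class. A saturated elementary extension of it is in the class, so it satisfies $\mathrm{Fil}(\sigma)$ for a scheme $\sigma$ whose frame is in the class. Then $(F,c)$ satisfies this sentence too. $\Box$

## 2 Contexts with brackets

In this section and the next, we fix

- a saturated structure with universe $W$,
- a definable function $\lambda$ from $W$ to a finite set of *labels*,
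- an integer $d\geq1$ and a definable relation $\lhd$ on $W$ such that $\lhd^{d+1}\subseteq\lhd$.

When $d=1$, the last condition says that $\lhd$ is transitive. The other values of $d$ are needed in Section 6 only.

**Definition 2.1 (Contexts and items)** An *item* is an expression $[\Gamma]_a$, where $a$ is a label and $\Gamma$ is a *context*, that is, a finite, possibly empty, multiset of smaller items. We write $\mathcal I$ for the set of all items.

A bracket stands for a point that has no name, and its contents describe what this point sees.

**Definition 2.2 (Realization)** A point $x$ *realizes* $[I_1,\dots,I_n]_a$ if $\lambda(x)=a$ and each $I_j$ is realized by some $y$ such that $x\lhd y$. We write $S(x)$ for the set of the items realized by $x$, and $C(x)$ for the union of the sets $S(y)$ such that $x\lhd y$.

Thus $S(x)$ is the set of the items $[\Gamma]_{\lambda(x)}$ such that all the items of $\Gamma$ are in $C(x)$. For a fixed item $I$, the conditions $I\in S(x)$ and $I\in C(x)$ are definable.

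**Definition 2.3 (Cleaning)** *Cleaning* is the rewrite relation generated by the following rules, applied at any position of an item.
$$[I,\Gamma]_a\longrightarrow[\Gamma]_a\qquad\qquad [\,[\cdots[I]_{a_d}\cdots]_{a_2}\,]_{a_1}\longrightarrow I$$
A set $D$ of items is *closed* if $I\in D$ and $I\longrightarrow J$ imply $J\in D$.

The first rule erases an item, for instance a duplicate. The second removes $d$ consecutive brackets. Unlike those of [4], these rules may lose information. We use them to compare items and not to normalize them.

**Proposition 2.1** *The set $C(x)$ is closed. The least closed set including $S(x)$ is the set $S^+(x)$ of the items realized by $x$ or by some $y$ such that $x\lhd^d y$.*

*Proof.* We show, by induction on $I$, that if $y$ realizes $I$ and $I\longrightarrow J$, then $J$ is realized by $y$ or by some $z$ such that $y\lhd^d z$.

If the rule is applied at the top of $I$, the first rule gives the first alternative and the second rule gives the second. Otherwise $I=[I',\Gamma]_a$ and $J=[J',\Gamma]_a$ with $I'\longrightarrow J'$. The item $I'$ is realized by some $y'$ such that $y\lhd y'$. By the induction hypothesis and the inclusion $\lhd^{d+1}\subseteq\lhd$, we get $J'\in C(y)$. Hence $y$ realizes $J$.

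As $\lhd^{d+1}\subseteq\lhd$ and $\lhd^{2d}\subseteq\lhd^d$, it follows that $C(x)$ and $S^+(x)$ are closed. Finally, if $x=x_0\lhd\dots\lhd x_d$ and $x_d$ realizes $I$, then $x$ realizes the item $[\cdots[I]_{\lambda(x_{d-1})}\cdots]_{\lambda(x_0)}$, which cleans to $I$. So every closed set including $S(x)$ includes $S^+(x)$. $\Box$

We use Kruskal's theorem [14] in the following form. In every infinite sequence $T_0,T_1,\dots$ of finite rooted trees whose nodes carry labels from a finite set, there are $i<j$ and an injection from $T_i$ to $T_j$ that preserves labels and closest common ancestors.

**Proposition 2.2**

1. *In every infinite sequence of items $I_0,I_1,\dots$ there are $i<j$ such that $I_j\longrightarrow^*I_i$.*
2. *There is no infinite strictly decreasing sequence of closed sets.*
3. *For every closed set $D$, there are finitely many items $J_1,\dots,J_r$ outside $D$ such that every item outside $D$ cleans, in zero or more steps, to one of them.*

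*Proof.* (1) View an item as a tree whose nodes are its brackets. Label each node with its subscript and with its depth modulo $d$. Kruskal's theorem gives $i<j$ and an embedding of $I_i$ in $I_j$.

With the first rule, erase from $I_j$ all the subtrees that contain no node of the image. A remaining node outside the image has exactly one child, since otherwise it would be the closest common ancestor of two nodes of the image. So these nodes form chains, lying above the image of the root or between the images of a node and of one of its children. As depths are preserved modulo $d$, the number of nodes in each chain is a multiple of $d$. The second rule removes these chains and leaves $I_i$.

(2) Given $D_0\supsetneq D_1\supsetneq\cdots$, choose $I_i$ in $D_i\setminus D_{i+1}$. If $i<j$ and $I_j\longrightarrow^*I_i$, then $I_i\in D_j\subseteq D_{i+1}$, a contradiction.

(3) Otherwise, we could choose an infinite sequence of items outside $D$, none of which cleans to an earlier one. This contradicts (1). $\Box$

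**Proposition 2.3** *If $D$ is closed, then the conditions $S(x)\subseteq D$ and $C(x)\subseteq D$ are definable.*

*Proof.* A closed set is included in $D$ if and only if it contains none of the items $J_1,\dots,J_r$ of Proposition 2.2. We apply this to $S^+(x)$ and to $C(x)$. By Proposition 2.1, these sets are closed, and $S(x)\subseteq D$ is equivalent to $S^+(x)\subseteq D$. For a fixed item, membership in each of them is definable. $\Box$

We can now compare points without referring to their names.

**Definition 2.4** We write $x\preceq y$ if $S(x)\subseteq S(y)$, and $x\blacktriangleleft y$ if $S(y)\subseteq C(x)$.

The set $S(x)$ contains $[\ ]_{\lambda(x)}$, and it contains $[I]_{\lambda(x)}$ exactly when $I\in C(x)$. Hence $x\preceq y$ if and only if $\lambda(x)=\lambda(y)$ and $C(x)\subseteq C(y)$. By Proposition 2.3, for each fixed $y$, the set of the points $x$ such that $x\preceq y$ is definable, without using $y$ as a parameter.

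**Proposition 2.4**

1. *If $x\lhd y$ then $x\blacktriangleleft y$.*
2. *If $x\blacktriangleleft y$, $x\preceq x'$ and $y'\preceq y$, then $x'\blacktriangleleft y'$.*
3. *If $n\geq1$ and $x\blacktriangleleft^n y$, then there is a point $y'$ such that $x\lhd^n y'$ and $y\preceq y'$.*

*Proof.* The first two statements follow from the definitions. We prove the third by induction on $n$.

Let $n=1$. We look for a point $y'$ such that $x\lhd y'$ and $y'$ realizes all the items of $S(y)$. Consider finitely many of these items, $[\Gamma_1]_a,\dots,[\Gamma_r]_a$, where $a=\lambda(y)$. The item $[\Gamma_1,\dots,\Gamma_r]_a$ is in $S(y)$, hence in $C(x)$. A $\lhd$-successor of $x$ that realizes it realizes each $[\Gamma_j]_a$. We conclude by saturation.

If $x\blacktriangleleft^n z\blacktriangleleft y$, the induction hypothesis gives $z'$ such that $x\lhd^n z'$ and $z\preceq z'$. By (2), $z'\blacktriangleleft y$, and we apply the case $n=1$. $\Box$

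## 3 Finitely many representatives

We want to map each point to a representative that realizes at least the same items, while preserving the relation $\blacktriangleleft$. We first show that few representatives are needed inside any definable set.

**Proposition 3.1** *Every definable set $X\subseteq W$ has a finite subset $Y$ such that, for every $x\in X$, there is a $y\in Y$ with $x\preceq y$.*

*Proof.* By splitting $X$ into finitely many definable parts, we may assume that all its points have the same label. Let $C(X)$ be the union of the sets $C(x)$ for $x\in X$. This set is closed, and Proposition 2.2 allows us to proceed by induction on it. The case where $X$ is empty is trivial.

Assume that each finite subset of $C(X)$ is included in $C(x)$ for some $x\in X$. By saturation, there is a $y\in X$ such that $C(X)\subseteq C(y)$, and we take $Y=\{y\}$.

Otherwise, there are items $I_1,\dots,I_n$ in $C(X)$ such that no $C(x)$ with $x\in X$ contains them all. Then $X$ is the union of the definable sets $X_j=\{x\in X\mid I_j\notin C(x)\}$. Each $C(X_j)$ is strictly included in $C(X)$, and we take the union of the finite sets given by the induction hypothesis. $\Box$

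For each closed set $D$, the set $\{x\mid S(x)\subseteq D\}$ is definable by Proposition 2.3. We fix a finite subset $Y(D)$ of it, as in Proposition 3.1, and a linear order on $Y(D)$.

The points of $Y(\mathcal I)$ are not enough. If a point $x$ is represented by $r$, then the successors of $x$ must be represented by points whose items are in $C(r)$. A point with several predecessors is subject to several such constraints. This leads to the following family.

**Proposition 3.2 (Termination)** *There is a finite family $\mathcal K$ of closed sets such that*

- *$\mathcal I\in\mathcal K$,*
- *the intersection of two members of $\mathcal K$ is in $\mathcal K$,*
- *if $D\in\mathcal K$ and $y\in Y(D)$, then $C(y)\in\mathcal K$.*

*Proof.* For a set $D$ of items, let $\partial D$ be the set of the items $I$ such that $[I]_a\in D$ for some label $a$. The operation $\partial$ is monotone. If $D$ is closed, then $\partial^dD\subseteq D$, by the second cleaning rule. If $y\in Y(D)$, then $S(y)\subseteq D$, so $C(y)\subseteq\partial D$.

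We start with the family $\{\mathcal I\}$ and repeat the following step. We choose a member $D$ that has not been treated yet, we add the sets $C(y)$ for $y\in Y(D)$, and we close the family under intersection. The sets that are new at this step are called the *children* of $D$. There are finitely many of them, and they are closed.

The family was closed under intersection before the step. So each child of $D$ is an intersection in which some $C(y)$ with $y\in Y(D)$ occurs, and hence it is included in $\partial D$.

Suppose that the process does not stop. By König's lemma, there is an infinite sequence $D_0,D_1,\dots$ of distinct sets, each a child of the previous one. Then $D_{i+d}\subseteq\partial^dD_i\subseteq D_i$ for all $i$. So the sequence $D_0,D_d,D_{2d},\dots$ is strictly decreasing, which contradicts Proposition 2.2. Thus the process stops, and its result is the required family. $\Box$

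**Definition 3.1 (Representative)** For a point $x$, let $D(x)$ be the least member of $\mathcal K$ that includes $S(x)$. The *representative* $\rho(x)$ of $x$ is the first point $y$ of $Y(D(x))$ such that $x\preceq y$.

The set $D(x)$ exists by the first two properties of $\mathcal K$. The point $\rho(x)$ exists by the choice of $Y(D(x))$.

**Proposition 3.3** *The function $\rho$ has a finite image and is definable. Moreover*

1. *$x\preceq\rho(x)$,*
2. *if $S(x)=S(y)$ then $\rho(x)=\rho(y)$,*
3. *$\rho(\rho(x))=\rho(x)$,*
4. *if $x\blacktriangleleft y$ then $\rho(x)\blacktriangleleft\rho(y)$.*

*Proof.* The image of $\rho$ is included in the finite union of the sets $Y(D)$ for $D\in\mathcal K$. The value $\rho(x)$ is determined by the conditions $S(x)\subseteq D$ and $x\preceq y$, for $D\in\mathcal K$ and $y\in Y(D)$. These are finitely many definable conditions. Statements (1) and (2) are immediate.

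(3) Let $r=\rho(x)$. As $S(x)\subseteq S(r)\subseteq D(x)$, we have $D(r)=D(x)$. If a point $y$ of $Y(D(x))$ satisfies $r\preceq y$, then it satisfies $x\preceq y$, so it does not come before $r$. As $r\preceq r$, we get $\rho(r)=r$.

(4) We have $S(y)\subseteq C(x)\subseteq C(\rho(x))$, and $C(\rho(x))$ is a member of $\mathcal K$. Hence $D(y)\subseteq C(\rho(x))$. As $S(\rho(y))\subseteq D(y)$, we get $\rho(x)\blacktriangleleft\rho(y)$. $\Box$

*Example.* Let us return to the five-point frame of the introduction, with the colours as labels and the transitive closure of $R$ as $\lhd$. We have $x_2\preceq y_2$. However, $x_1$ belongs to $Y(\mathcal I)$, so $\mathcal K$ contains $C(x_1)=\{[\ ]_2\}$, and this set is $D(x_2)$. As $y_2$ realizes $[[\ ]_3]_2$, it cannot represent $x_2$. The harmful identification is avoided.

*Example.* In $(\mathbb N,>)$ with one label, the point $n$ realizes the items with at most $n+1$ levels of brackets. So all the points have different descriptions. But a saturated extension contains a point $r$ such that $S(r)=C(r)=\mathcal I$. We may take $Y(\mathcal I)=\{r\}$ and $\mathcal K=\{\mathcal I\}$, and then $\rho$ is constant. The useless distinctions disappear.

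## 4 Filtration of $m$-transitive frames

Let $(F,c)$ be a saturated coloured $m$-transitive frame. The *cluster* of a point $x$ is the set of the points $y$ such that $x\,R^*\,y$ and $y\,R^*\,x$. We apply the two previous sections with $d=1$ and with the following choices:

- $\lambda(x)$ is the set of the colours that occur in the cluster of $x$,
- $x\lhd y$ if $x\,R^*\,y$ and not $y\,R^*\,x$.

Both are definable, because $R^*=R^0\cup\dots\cup R^m$, and $\lhd$ is transitive. Two points of the same cluster have the same label and the same $\lhd$-successors. So they realize the same items and have the same representative.

**Definition 4.1 (The finite frame)** Let $h(x)=(c(x),\rho(x))$, let $U$ be the image of $h$, and let $c'(a,r)=a$. We put $(a,r)\,R'_i\,(b,s)$ if the pair $(a,b)$ is $i$-allowed and, moreover, $r=s$ or $r\blacktriangleleft s$. We write $F'$ for the frame $(U,R'_1,\dots,R'_k)$.

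Let $r$ be a representative. If $(a,r)=h(x)$, then $a\in\lambda(x)=\lambda(r)$. Conversely, if $a\in\lambda(r)$, then the cluster of $r$ contains a point $x$ of colour $a$, and $h(x)=(a,\rho(r))=(a,r)$. Thus $(a,r)$ is in $U$ if and only if $a\in\lambda(r)$, and in this case it is the image of a point of the cluster of $r$.

**Proposition 4.1** *The function $h$ is a definable filtration of $(F,c)$ onto $(F',c')$.*

*Proof.* By Proposition 3.3, $U$ is finite and $h$ is definable. The first and third conditions of Definition 1.2 hold by construction.

Assume $x\,R_i\,y$. The pair $(c(x),c(y))$ is $i$-allowed. If $x$ and $y$ are in the same cluster, then $\rho(x)=\rho(y)$. Otherwise $x\lhd y$, and $\rho(x)\blacktriangleleft\rho(y)$ by Propositions 2.4(1) and 3.3(4). In both cases $h(x)\,R'_i\,h(y)$. $\Box$

**Proposition 4.2** *The frame $F'$ is $m$-transitive.*

*Proof.* Consider a path from $(a,r)$ to $(b,s)$ in $F'$. We must find another one, of length at most $m$. Choose a point $x$ in the cluster of $r$ such that $h(x)=(a,r)$.

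If $r=s$, choose a point $y$ in the same cluster such that $h(y)=(b,r)$. There is a path of length at most $m$ from $x$ to $y$ in $F$. By Proposition 4.1, its image by $h$ is a path in $F'$.

Assume now $r\neq s$. Omitting the steps that keep the second component, we get $r\blacktriangleleft^ts$ for some $t\geq1$. By Proposition 2.4(3) and the transitivity of $\lhd$, there is a point $s'$ such that $r\lhd s'$ and $s\preceq s'$. As $b\in\lambda(s)=\lambda(s')$, the cluster of $s'$ contains a point $y$ of colour $b$. We have $x\,R^*\,y$, so there is a path
$$x=z_0\;R\;z_1\;R\;\cdots\;R\;z_n=y\qquad\text{with } n\leq m .$$

Let $j$ be the least index such that $z_j$ is in the cluster of $s'$. As $r\lhd s'$, we have $j\geq1$. All the points $z_j,\dots,z_n$ are in the cluster of $s'$. We redirect this final part of the path to $s$, by setting
$$u_l=h(z_l)\quad\text{if } l<j,\qquad\qquad u_l=(c(z_l),s)\quad\text{if } l\geq j .$$
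For $l\geq j$ we have $c(z_l)\in\lambda(s')=\lambda(s)$, so $u_l\in U$. Moreover $u_0=(a,r)$ and $u_n=(b,s)$.

Let $l<n$ and let $i$ be such that $z_l\,R_i\,z_{l+1}$. We check that $u_l\,R'_i\,u_{l+1}$. The colours of $u_l$ and $u_{l+1}$ are those of $z_l$ and $z_{l+1}$, so they form an $i$-allowed pair. It remains to compare the second components.

- If $l<j-1$, we use Proposition 4.1.
- If $l\geq j$, both are equal to $s$.
- If $l=j-1$, the point $z_l$ reaches the cluster of $s'$ and does not belong to it. So $z_l\lhd s'$, and hence $z_l\blacktriangleleft s'$. As $z_l\preceq\rho(z_l)$ and $s\preceq s'$, Proposition 2.4(2) gives $\rho(z_l)\blacktriangleleft s$.

Thus $u_0,\dots,u_n$ is a path in $F'$, of length at most $m$. $\Box$

Propositions 1.1, 4.1 and 4.2 give our main result.

**Proposition 4.3 (Filtration)** *For all $m$ and $k$, the class of the $m$-transitive frames with $k$ relations admits definable filtration.*

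## 5 Decidability

We consider propositional dynamic logic with converse and the universal modality. Its formulas and programs are
$$A=p\mid\bot\mid A\to A\mid[\pi]A$$
$$\pi=i\mid i^-\mid\mathsf u\mid\pi;\pi\mid\pi\cup\pi\mid\pi^*\mid A?$$
The programs $i$, $i^-$ and $\mathsf u$ denote $R_i$, its converse and $W\times W$. The other constructions have their usual meaning, and $R_\pi$ is the relation denoted by $\pi$. The basic modal language uses only the programs $i$. The tense language uses $i$ and $i^-$.

Let $\Sigma$ be the Fischer–Ladner closure [10] of a formula $A$, where $i$, $i^-$ and $\mathsf u$ are treated as atomic programs. It is a finite set, computable from $A$.

**Proposition 5.1** *Consider a model on a frame $F$, and let $c(x)$ be the set of the formulas of $\Sigma$ that are true at $x$. Let $h$ be a filtration of $(F,c)$ onto $(F',c')$. Declare a variable $p$ true at a point $u$ of $F'$ when $p\in c'(u)$. Then a formula $B$ of $\Sigma$ is true at $u$ if and only if $B\in c'(u)$.*

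*Proof.* This is the filtration lemma of [10]. It is proved by a simultaneous induction with the following statements, for $[\pi]B\in\Sigma$:

- (i) if $x\,R_\pi\,y$ then $h(x)\,R'_\pi\,h(y)$,
- (ii) if $u\,R'_\pi\,v$ and $[\pi]B\in c'(u)$, then $B\in c'(v)$.

The definition of the relations of $F'$ is used only for atomic programs. For $i$ and $i^-$, statement (i) is the second condition of Definition 1.2. Statement (ii) follows from the third condition, since $c'(u)$ and $c'(v)$ are then the colours of two points related by $R_\pi$. For $\mathsf u$, statement (i) is trivial, and (ii) holds because $c'(u)$ and $c'(v)$ are colours of points of $F$.

The cases of compound programs are as usual. For instance, if $[\pi^*]B\in c'(u)$, then $B$ and $[\pi][\pi^*]B$ are in $c'(u)$, and (ii) for $\pi$ carries $[\pi^*]B$ along every $R'_\pi$-path.

Finally, if $[\pi]B\in c'(u)$, then this formula is true at $u$, by (ii) and the induction hypothesis for $B$. If $[\pi]B\notin c'(u)$, write $u=h(x)$ and choose $y$ such that $x\,R_\pi\,y$ and $B$ is false at $y$. By (i) and the induction hypothesis, $[\pi]B$ is false at $u$. $\Box$

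The construction of Section 3 gives no explicit bound on the size of $F'$. Definability nevertheless yields a computable one.

**Proposition 5.2** *Let $\tau$ be a first-order sentence whose class of frames admits definable filtration. From $\tau$ and an integer $q$, we can compute an integer $N$ such that every frame of the class, coloured with $q$ colours, has a filtration in the class with at most $N$ points.*

*Proof.* Let $\tau_q$ be the conjunction of $\tau$ and of the sentence saying that each point has exactly one of the $q$ colours. The schemes whose frame satisfies $\tau$ can be enumerated effectively. Every model of $\tau_q$ satisfies $\mathrm{Fil}(\sigma)$ for one of them. By the compactness theorem, there are finitely many such schemes $\sigma_1,\dots,\sigma_n$ for which the sentence
$$\tau_q\to\mathrm{Fil}(\sigma_1)\vee\dots\vee\mathrm{Fil}(\sigma_n)$$
is valid. By the completeness theorem, we find such a list by enumerating first-order proofs. We take for $N$ the largest size of the frames of these schemes. $\Box$

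**Proposition 5.3 (Finite model property and decidability)** *A formula of propositional dynamic logic with converse and the universal modality that is satisfiable in an $m$-transitive frame is satisfiable in a finite $m$-transitive frame. Satisfiability is decidable, even when $m$ and $k$ are part of the input.*

*In particular, for every $m$, the normal modal logic axiomatized by $\Diamond^{m+1}p\to p\vee\Diamond p\vee\dots\vee\Diamond^mp$ and the tense logic of $m$-transitive frames have the finite model property and are decidable.*

*Proof.* Let $N$ be given by Propositions 4.3 and 5.2, for $q=2^{|\Sigma|}$. By Proposition 5.1, a formula $A$ satisfiable in an $m$-transitive frame is satisfiable in one with at most $N$ points. It suffices to examine these frames, with all the valuations of the variables of $A$. $\Box$

## 6 Application to other conditions on paths

Let $d\geq1$ and $n>l\geq1$ be such that $d$ divides $n-l$. Consider the condition
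$$R^n\subseteq R^l\cup R^{l+d}\cup\dots\cup R^{n-d}.\tag{$*$}$$
For $d=l=1$, it is the variant of $(n-1)$-transitivity in which paths of length zero are excluded, also discussed in [5]. For $d=n-l$, it is $R^n\subseteq R^l$. For the latter condition with $l\geq2$, the lack of a definable filtration is pointed out by Takahashi [18]. Our aim in this section is to supply these filtrations, and so to handle converse and iteration over these frames.

**Proposition 6.1** *The class of the frames that satisfy $(*)$ admits definable filtration, and the fibres of the filtration can be defined by modal formulas built on the colours. Over this class, propositional dynamic logic with converse and the universal modality has the finite model property and is decidable.*

*Proof.* Let $(F,c)$ be a saturated coloured frame that satisfies $(*)$. A path of length at least $n$ can be replaced by a shorter one with the same ends. The new length is at least $l$ and is congruent to the old one modulo $d$. This has two consequences.

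- The relation $\lhd=\bigcup_{j\geq0}R^{1+jd}$ is the union of those of these powers whose exponent is less than $n$. So it is definable. It satisfies $\lhd^{d+1}\subseteq\lhd$.
- If $x\lhd^ny$, then there is a path from $x$ to $y$ whose length is in $\{l,l+d,\dots,n-d\}$.

We apply Sections 2 and 3 with this relation and with $\lambda=c$. Let $U$ be the image of $\rho$, coloured by $c$. Put $r\,R'_i\,s$ if the pair $(c(r),c(s))$ is $i$-allowed and $r\blacktriangleleft s$. The function $\rho$ preserves colours, and $R\subseteq\lhd$. So $\rho$ is a definable filtration, by Propositions 2.4(1) and 3.3.

Consider a path of length $n$ from $r$ to $s$ in this finite frame. By Proposition 2.4(3), there is a point $s'$ such that $r\lhd^ns'$ and $s\preceq s'$. So there is a path $r=z_0\,R\cdots R\,z_t=s'$ in $F$, with $t\in\{l,l+d,\dots,n-d\}$.

We have $\rho(z_0)=r$ and $c(s)=c(s')$. From $z_{t-1}\blacktriangleleft s'$ and Proposition 2.4(2), we also get $\rho(z_{t-1})\blacktriangleleft s$. Hence $\rho(z_0),\dots,\rho(z_{t-1}),s$ is a path of length $t$ from $r$ to $s$, and the finite frame satisfies $(*)$. Proposition 1.1 then gives the first statement.

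As $\lhd$ is a finite union of powers of $R$, the conditions $I\in S^+(x)$ and $I\in C(x)$ are expressed by modal formulas built on the colours. By the proofs of Propositions 2.3 and 3.3, the fibres of $\rho$ are Boolean combinations of such conditions and of colours. The last statement follows from Propositions 5.1 and 5.2, as in Proposition 5.3. $\Box$

*Remark.* This simpler construction, which ignores clusters, does not prove Proposition 4.3, even for $m=1$. Consider the 1-transitive frame with the edges
$$x\to y\to x\qquad\qquad w\to y'\to x'\qquad w\to x'$$
where $x$ and $x'$ have colour $a$, $y$ and $y'$ have colour $b$, and $w$ has a third colour. Take $\lambda=c$ and let $\lhd$ be the transitive closure of $R$. The set $C(w)$ belongs to $\mathcal K$, and as a consequence $x$, $x'$ and $y'$ are their own representatives. We have $x\blacktriangleleft y'\blacktriangleleft x'$, so the construction creates a path from $x$ to $x'$. But $x\neq x'$, and the pair $(a,a)$ is not allowed. In Section 4, the relation $x\blacktriangleleft y'$ fails, because $x$ sees no point outside its own cluster.

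## Conclusion

The intermediate points required by $m$-transitivity cannot be computed from the ends of a path, but they do not need names. Once points are described by bracketed expressions, finitely many representatives suffice, and short paths of the original frame can be redirected to them. This gives a filtration, and with it the finite model property and decidability.

The bound we obtain on finite models is computable, but we have given no estimate of it, and we have not determined the complexity of these logics. Our proofs also do not cover all the conditions that bound a power of $R$ by a union of smaller powers. The conditions $R^n\subseteq R^l\cup R^0$ with $2\le l<n$ are a natural next case.
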